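\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ann}{\mathcal{A}}
\newcommand{\Loops}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{On the Lax--Phillips conjecture for polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

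\begin{document}

\begin{abstract}
We prove that a polygonal obstacle in the plane which admits a periodic
billiard trajectory has resonances converging to the real axis. If $L$ is the
length of the trajectory, taken with an even number of reflections, then at
least $r^{3/2-\eps}$ resonances of modulus at most $r$ lie within distance
$\eps$ of the lattice $(2\pi/L)\ZZ$. Nothing is assumed about the other trapped
rays or about the vertices. For obstacles whose sides make rational angles with
one another, every form of trapping produces resonances with
$$
|\Im\lambda|\leq|\lambda|^{-\kappa}
$$
for some $\kappa>0$. Thus the original conjecture of Lax and Phillips on
trapping, which is false for smooth obstacles, holds for rational polygons.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Ob\subset\RR^2$ be a finite union of disjoint closed polygons, each
bounded by a simple closed broken line, and let $H$ be the nonnegative
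Dirichlet or Neumann Laplacian on $\Omega=\RR^2\setminus\Ob$. By a \emph{ray} we
mean a billiard trajectory in $\overline\Omega$ that does not hit a vertex. We
call $\Ob$ \emph{trapping} if some disc contains arbitrarily long rays, and
\emph{rational} if the angle between any two of its sides is a rational multiple
of $\pi$.

Let $\Res$ be the set of resonances, repeated according to multiplicity. These
are the poles of the continuation of the cutoff resolvent
$\chi(H-\lambda^2)^{-1}\chi$ from $\Im\lambda>0$ to the sector
$-\pi/4<\arg\lambda\leq0$. By Rellich's theorem none of them is real.

We prove the following two theorems.

\begin{theorem}\label{theorem:main}
Suppose that $\Ob$ admits a periodic ray. Let $L$ be its length, the ray being
traversed twice if it has an odd number of reflections. Then for every $\eps>0$
and all sufficiently large $r$,
$$
\#\Big\{\lambda\in\Res:\ r^{1-\eps}\leq|\lambda|\leq r,\ \
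\dist\Big(\lambda,\frac{2\pi}{L}\ZZ\Big)<\eps\Big\}\geq r^{3/2-\eps}.
$$
In particular, there are resonances $\lambda_j$ with $\Re\lambda_j\to\infty$ and
$$
\Im\lambda_j\to0,\qquad \Re\lambda_j\in\frac{2\pi}{L}\ZZ+o(1).
$$
\end{theorem}

\begin{theorem}\label{theorem:rational}
Suppose that $\Ob$ is rational and trapping. Then it admits a periodic ray.
With $L$ as above, for every $\eps>0$ there is $\kappa>0$ such that, for all
sufficiently large $r$,
$$
\#\Big\{\lambda\in\Res:\ r^{1-\eps}\leq|\lambda|\leq r,\ \
\dist\Big(\lambda,\frac{2\pi}{L}\ZZ\Big)<r^{-\kappa}\Big\}\geq r^{3/2-\eps}.
$$
\end{theorem}

The polygons need not be convex, vertices may be collinear, and any number of
other closed orbits, diffractive or not, may share their lengths with iterates
of the given one. Theorem~\ref{theorem:main} applies whenever two parallel sides
face each other across an unobstructed perpendicular segment. It also applies to
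an open set of obstacles, since the triangular orbit joining the feet of the
altitudes of an acute triangle persists when the three reflecting sides are
moved slightly.

Lax and Phillips \cite{LP} conjectured, for smooth obstacles, that trapping
always forces a sequence of resonances to approach the real axis. Ikawa
\cite{Ik83} disproved this with two strictly convex bodies. He later proposed the
modified conjecture that some strip contains infinitely many resonances; see
\cite{CP} for recent progress. The original conclusion is known to hold when
trapping is stable enough to support quasimodes with rapidly decaying errors, by
Tang--Zworski \cite{TZ} and Stefanov \cite{St}. It also holds in an example of
Ikawa \cite{Ik85}, two convex bodies whose curvature vanishes at the ends of the
trapped ray.

For polygons, Baskin--Wunsch \cite{BW} obtained a logarithmic resonance-free
region in the nontrapping case, assuming that no three vertices are collinear,
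and Galkowski \cite{Ga} studied the optimal size of such regions on conic
manifolds. The singularities of the wave trace at a fixed time were computed by
Hillairet \cite{Hi} and Ford--Wunsch \cite{FW}. By the method of
Bardos--Guillot--Ralston \cite{BGR} and Sj\"ostrand--Zworski \cite{SZ}, a
singularity that is not cancelled yields resonances in a logarithmic
neighborhood of the real axis. Trapping between parallel sides was studied by
Chandler-Wilde, Spence, Gibbs and Smyshlyaev \cite{CSGS}, who proved polynomial
resolvent bounds for a class of obstacles that includes two aligned squares. The
bouncing ball quasimodes available there satisfy only
$\|(H-\lambda^2)u\|=O(\|u\|)$, which is far from what \cite{TZ,St} require.
Resonances approaching the axis are predicted for two parallel mirrors by the
formal theory of open resonators \cite{We}. We have not found in the literature
a proof that any polygonal obstacle has infinitely many resonances even in a
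strip.

As in \cite{Ik85} and in Guillop\'e--Zworski \cite{GZ}, we obtain resonances
from a lower bound on the wave trace at times that grow with the frequency
$h^{-1}$. To come within $\eps$ of the axis one needs times
$C_\eps\log(1/h)$ with $C_\eps$ arbitrarily large. At such times there can be
more closed diffractive orbits than any given power of $1/h$, so we do not sum
over them. Instead we compute the trace with wave packets, in the manner of
Combescure--Ralston--Robert \cite{CRR}. A band of periodic rays carries about
$h^{-3/2}$ packets, which accounts for the exponent in the theorems. The
difficulty is that at least as many packets pass within $h^{1/2}$ of a vertex,
so they cannot be discarded. We cut each of these, at the moment it reaches the
vertex, into narrower packets. Apart from a piece of small norm, the narrow
packets miss the vertex and obey geometric optics, and we show that for most
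initial conditions they do not return. What remains is a sum over geodesic loops,
and a suitable test function gives all of its terms the same sign, up to a small
error.

One case of the conjecture for polygons is not settled here, that of an
irrational obstacle which is trapping but has no periodic ray. We do not know
whether such obstacles exist. Forni \cite{Fo} has announced that every bounded
polygon contains a periodic orbit, but if $\Ob$ is enclosed in a box, that orbit
may hit the box.

\section{Polygonal geometry}\label{section:geometry}

Let $X$ be the flat surface obtained by gluing two copies of $\overline\Omega$
along the boundary. We identify $\Omega$ with one of the two sheets, and write
$p:X\to\overline\Omega$ for the projection and $\iota$ for the involution that
exchanges the sheets. The set $\Sigma$ of vertices of $\Ob$ becomes the set of
cone points of $X$, and rays are the projections of geodesics of
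$X\setminus\Sigma$. There is $c_0>0$ with the following property: if
$\dist(y,\Sigma)\geq d$ and $d\leq1$, then the disc $D(y,c_0d)\subset X$ is
isometric to a Euclidean disc and meets at most one side.

If a ray is reflected successively by sides whose reflections are
$\sigma_1,\dots,\sigma_k$, we call $\sigma_1\cdots\sigma_k$ its \emph{unfolding
isometry}. Let $\gamma$ be the geodesic that leaves $y\in\Omega$ in the direction
$\theta\in S^1$. Continuing the chart $p$ along $\gamma$ gives the
\emph{developing map}, which sends $\gamma(t)$ to $y+t\theta$. Let $g_t$ be the
unfolding isometry of $\gamma|_{[0,t]}$. On a disc as above centered at
$\gamma(t)$, the developing map is $g_t\circ p$ on the sheet of $\gamma(t)$, and
$g_t\sigma\circ p$ on the other sheet, for some reflection $\sigma$ in a side. We
use this map to identify functions on that disc with functions on a disc
centered at $y+t\theta$.

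If a geodesic segment stays at distance greater than $d$ from $\Sigma$, then the
inverse of the developing map extends to a local isometry from the
$d$-neighborhood of the developed segment into $X\setminus\Sigma$. Every straight
segment in this neighborhood is therefore the development of a geodesic.

For $T>0$ let $\G(T)$ be the set of unfolding isometries of rays of length at
most $T$ with endpoints in $\Omega$, and put $N(T)=\#\G(T)$. This set contains
the identity and the reflections in all sides. We need two facts about the
billiard, which are proved in the appendices.

\begin{prop}\label{prop:complexity}
For every $\Ob$ we have $\log N(T)=o(T)$ as $T\to\infty$. If $\Ob$ is rational,
then $N(T)=O(T^D)$ for some $D\geq1$.
\end{prop}

\begin{prop}\label{prop:periodic}
A rational trapping obstacle admits a periodic ray.
\end{prop}

\section{Analytic preliminaries}\label{section:prelim}

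\subsection{The regularized trace}
Let $H_0=|D|^2$ be the Laplacian on $\RR^2$. For $u\in C_c^\infty((0,\infty))$
set
$$
\Tr u=\tr\big(u(\sqrt H)\oplus0-u(\sqrt{H_0})\big),
$$
where the direct sum refers to $L^2(\RR^2)=L^2(\Omega)\oplus L^2(\Ob)$. This is
the integral over the diagonal of the difference of the two Schwartz kernels.
Resonances enter our argument only through the following result.

\begin{prop}[Bruneau--Petkov]\label{prop:BP}
For all large $R$ there are a set
$\Lambda_R\subset\Res\cap\{R/4<|\lambda|<4R\}$ with $\#\Lambda_R=O(R^2)$, and a
function $q_R$ which is holomorphic and $O(R)$ on
$\{R/2\leq\Re\mu\leq2R,\ |\Im\mu|\leq1\}$, such that
$$
\Tr u=\sum_{\lambda\in\Lambda_R}\frac1\pi\int
\frac{|\Im\lambda|}{|\mu-\lambda|^2}\,u(\mu)\,d\mu+\int q_R(\mu)u(\mu)\,d\mu
$$
for all $u\in C_c^\infty((R/2,2R))$.
\end{prop}

This is \cite[Theorem 1]{BP} for the black box operators $R^{-2}H$ and
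$R^{-2}H_0$, together with the usual upper bound on the number of resonances
\cite{Sj}; see also \cite{PZ}. In \cite{BP} the formula is written in the
variable $z=\mu^2/R^2$. Passing to $\mu$ changes each Lorentzian by a
holomorphic term of size $O(1/R)$, which we have included in $q_R$.

\subsection{Parameters}
Fix $0<\delta\leq10^{-3}$. Until \S\ref{section:proof} we consider a small $h>0$
and a time $T$ such that
\begin{equation}\label{standing}
2\leq T\leq h^{-\delta},\qquad N(T+1)\leq h^{-\delta}.
\end{equation}
All estimates are uniform in such $T$. We abbreviate $\G=\G(T+1)$, and write
$\G^k$ for the set of products of $k$ elements of $\G$. We will use the lengths
$$
w_1=h^{\frac23-8\delta}\ \ll\ w_0=h^{\frac12-8\delta}\ \ll\
w=h^{\frac12-9\delta}\ \ll\ w_2=h^{\frac13-9\delta}\ \ll\ \tau=h^{\frac17},
$$
and we note that $w_2\ll\tau^2$.

Choose an even real function $\beta\in C_c^\infty((-1,1))$ with $\hat\beta\geq0$
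and $\hat\beta(0)>0$. Choose also an even cutoff $\chi\in C_c^\infty((-2,2);[0,1])$
equal to $1$ on $[-1,1]$. For $\mu>0$ put
\begin{equation}\label{testfunction}
f(\mu)=(h\mu)^{-1/2}\beta(h\mu)\big(1-\chi(h^{1-4\delta}\mu)\big),\qquad
F(\mu)=f(\mu)e^{-iT\mu},
\end{equation}
and extend both functions evenly. Then $f$ is real, is supported in
$h^{-1+4\delta}\leq|\mu|\leq h^{-1}$, and satisfies
\begin{equation}\label{fbounds}
|f^{(k)}(\mu)|\leq C_kh^{-2\delta}|\mu|^{-k}.
\end{equation}
Our goal is a lower bound for $\Tr F$.

\subsection{Wave packets}
Let $P$ be the square root of the Friedrichs Laplacian on $X$. The operator $H$
is the restriction of $P^2$ to functions with $u\circ\iota=\varsigma u$, where
$\varsigma=-1$ in the Dirichlet case and $\varsigma=1$ in the Neumann case. We
also write $\iota u=u\circ\iota$.

Fix a real radial $a\in C_c^\infty(D(0,1))$ with $\|a\|_{L^2}=1$, and set
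$$
a_\rho(x)=\rho^{-1}a(x/\rho),\qquad
\varphi^\rho_{y,\eta}(x)=a_\rho(x-y)e^{i\eta\cdot(x-y)}.
$$
We use \emph{wide} packets, with $\rho=h^{1/2}$, and \emph{narrow} packets, with
$\rho=h^{2/3}$. They are regarded as functions on $X$ whenever $D(y,3\rho)$ is a
Euclidean disc in $X$. We always write $\theta=\eta/|\eta|$. By Fourier inversion,
for a smooth function $\psi$ and an operator $A$ with smooth kernel,
\begin{equation}\label{inversion}
\begin{aligned}
\frac1{(2\pi)^2}\int\ang{\psi,\varphi^\rho_{y,\eta}}\varphi^\rho_{y,\eta}\,d\eta
&=a_\rho(\cdot-y)^2\psi,\\
\frac1{(2\pi)^2}\int\ang{A\varphi^\rho_{y,\eta},\varphi^\rho_{y,\eta}}\,d\eta
&=\int A(x,x)\,a_\rho(x-y)^2\,dx.
\end{aligned}
\end{equation}

\begin{lemma}\label{lemma:local}
Let $b$ be even and supported in $|\mu|\leq C/h$, with
$|b^{(k)}|\leq C_kh^{-1+(1-4\delta)k}$ for all $k$. Let
$\varphi=\varphi^\rho_{y,\eta}$. Then, modulo $O_{L^2}(h^\infty)$, the functions
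$b(P)\varphi$ and $b(|D|)\varphi$ are supported in $D(y,2\rho)$ and are equal.
\end{lemma}

\begin{proof}
Write $b(P)=(2\pi)^{-1}\int\hat b(t)\cos(tP)\,dt$, and similarly for $|D|$. The
integral of $|\hat b|$ over $|t|\geq\rho$ is $O(h^\infty)$. For $|t|<\rho$ we use
finite speed of propagation.
\end{proof}

Define
\begin{gather*}
\Omega_T=\{y\in\Omega:\ \dist(y,\Sigma)>w,\ \dist(y,\Ob)<3T\},\\
\Ann=\{\eta\in\RR^2:\ \tfrac12h^{-1+4\delta}\leq|\eta|\leq2h^{-1}\},
\end{gather*}
where distances to $\Sigma$ are measured in $X$. For the wide packet
$\varphi=\varphi_{y,\eta}$ put
$$
J_j(y,\eta)=\ang{e^{-iTP}\varphi,\ \iota^jf(P)\varphi},\qquad j=0,1.
$$
By \eqref{fbounds} we have $J_j=O(h^{-2\delta})$.

\begin{lemma}\label{lemma:reduction}
We have
$$
\Tr F=\frac1{(2\pi)^2}\int_{\Omega_T}\int_{\Ann}(J_0+\varsigma J_1)\,d\eta\,dy
+O(h^{-1-20\delta}).
$$
\end{lemma}

\begin{proof}
Let $K$ be the kernel of $F(P)$. On the diagonal, the kernel of $F(\sqrt H)$ is
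the $\iota$-invariant function $k(x)=K(x,x)+\varsigma K(\iota x,x)$. The kernel
of $F(\sqrt{H_0})$ on the diagonal is the constant
$k_0=(2\pi)^{-1}\int_0^\infty F(\mu)\mu\,d\mu=O(h^\infty)$.

The surface $X$ is bi-Lipschitz to a smooth surface with Euclidean ends. By
Nash's inequality its heat kernel is therefore $O(1/t)$ for $t\leq1$. Since
$|F(\mu)|\leq Ch^{-2\delta}e^{-h^2\mu^2}$, this gives $K=O(h^{-2-2\delta})$. The
set $\{\dist(x,\Sigma)\leq2w\}$ thus contributes
$O(w^2h^{-2-2\delta})=O(h^{-1-20\delta})$ to $\Tr F$.

Suppose next that $d=\dist(x,\Ob)\geq2T$. Split $\hat F$ smoothly into a part
supported in $|t|<d$ and a part supported in $|t|>3d/4$. By finite speed of
propagation the first part contributes equally to $k(x)$ and to $k_0$. By
\eqref{fbounds}, the second part is the Fourier transform of a multiplier of size
$O((h/d)^\infty\ang{\mu}^{-\infty})$. Hence $k(x)-k_0=O((h/d)^\infty)$.

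The function $m(x)=\int_{p^{-1}\Omega_T}a_\rho(x-y)^2\,dy$, with $\rho=h^{1/2}$,
is $\iota$-invariant and takes values in $[0,1]$. It equals $1$ outside the two
regions just considered, and its support has area $O(T^2)$. So
$\Tr F=\frac12\int_Xmk\,dx+O(h^{-1-20\delta})$. By \eqref{inversion} this is the
asserted formula, with $\RR^2$ in place of $\Ann$.

If $\eta\notin\Ann$, then $f(P)\varphi=O(h^\infty)$ by Lemma~\ref{lemma:local}.
This disposes of the range $|\eta|\leq h^{-2}$. By interior elliptic estimates,
the derivatives of $K$ of order $n$ are $O(h^{-C-n})$ on the supports of the
packets. So $J_j=O(h^{-C}(h|\eta|)^{-n})$ for every $n$, which disposes of
$|\eta|\geq h^{-2}$.
\end{proof}

\section{Propagation of wave packets}\label{section:propagation}

In this section $\varphi=\varphi^\rho_{y,\eta}$ is a wide or a narrow packet with
$\frac14h^{-1+4\delta}\leq|\eta|\leq4h^{-1}$. Modulo $O(h^\infty)$ in every
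Sobolev norm, its Fourier transform is supported in
\begin{equation}\label{frequency}
|\xi-\eta|\leq h^{-\delta}/\rho,\qquad\text{where}\quad
\big|\xi/|\xi|-\theta\big|\leq Ch^{1-5\delta}/\rho .
\end{equation}
Its spreading in space is measured by
$$
s_\rho(t)=h^{-6\delta}(\rho+th/\rho).
$$
For $0\leq t\leq T$ we have $s_\rho(t)\leq2h^\delta w_0$ for wide packets, and
$s_\rho(t)\leq2h^{2\delta}w_2$ for narrow packets.

\begin{lemma}\label{lemma:free}
For $0\leq t\leq T$, the function $e^{-it|D|}\varphi$ and all its derivatives in
$(t,x)$ are $O_{L^2}(h^\infty)$ outside $D(y+t\theta,s_\rho(t))$.
\end{lemma}

\begin{proof}
In the Fourier integral for $e^{-it|D|}\varphi$, insert a smooth cutoff to
\eqref{frequency} and use the variable $\zeta=\rho(\xi-\eta)$. The amplitude is
then $\rho^{-1}$ times a bounded family of Schwartz functions. The phase
$(x-y)\cdot\xi-t|\xi|$ has $\zeta$-gradient $(x-y-t\xi/|\xi|)/\rho$. Outside the
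disc, the length of this gradient is at least
$$
\frac{|x-y-t\theta|}{2\rho}\geq\frac12h^{-6\delta}(1+th/\rho^2).
$$
The higher derivatives of the phase are $O(h^{-4\delta}th/\rho^2)$, which is
smaller. Each integration by parts therefore gains a factor
$C\rho/|x-y-t\theta|\leq Ch^{6\delta}$.
\end{proof}

\begin{prop}\label{prop:transport}
Let $\gamma$ be the geodesic of $X$ with initial data $(y,\theta)$. Suppose that
$t_0\leq T$ and that
\begin{equation}\label{clearance}
\dist(\gamma(t),\Sigma)\geq h^{-\delta}s_\rho(t),\qquad0\leq t\leq t_0.
\end{equation}
Let $U(t)$ be the function on $D(\gamma(t),2s_\rho(t))\subset X$ that corresponds
under the developing map to
$$
\chi\big(|x-y-t\theta|/s_\rho(t)\big)\,e^{-it|D|}\varphi.
$$
Then $e^{-itP}\varphi=U(t)+O_{L^2}(h^\infty)$ for $0\leq t\leq t_0$.
\end{prop}

\begin{proof}
By \eqref{clearance} these discs are Euclidean, so $U$ is smooth and is supported
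away from $\Sigma$. Lemma~\ref{lemma:free} gives
$(\partial_t^2+P^2)U=O_{L^2}(h^\infty)$. Moreover $U(0)=\varphi$ and
$\partial_tU(0)=-i|D|\varphi+O(h^\infty)$.

Choose a bounded cutoff $b$ as in Lemma~\ref{lemma:local} which vanishes near $0$
and equals $1$ for $\frac18h^{-1+4\delta}\leq|\mu|\leq8h^{-1}$. That lemma gives
$v:=(1-b(P))\varphi=O(h^\infty)$, and hence
$\|Pv\|^2\leq\|v\|\,\|P^2v\|=O(h^\infty)$. Applying the lemma to $|\mu|b(\mu)$, we
obtain $P\varphi=|D|\varphi+O(h^\infty)$. Thus $U(t)$ and $e^{-itP}\varphi$ have
the same Cauchy data modulo $O(h^\infty)$. The claim follows from Duhamel's
formula and the bound $\|P^{-1}\sin(tP)\|\leq t$.
\end{proof}

\section{Rays that pass near a vertex}\label{section:vertex}

Let $B\subset\Omega_T\times S^1$ be the set of initial data whose geodesic comes
within distance $w$ of $\Sigma$ at some time in $[0,T]$. For such data, the line
$y+\RR\theta$ passes within $w$ of the finite set $\G\Sigma\subset\RR^2$. Since
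$\Omega_T$ has diameter $O(T)$,
\begin{equation}\label{measureB}
|B|\leq CTw\,\#\G\leq Ch^{\frac12-11\delta}.
\end{equation}
The trivial bound on $J_j$ is therefore not enough on $B$. We will use it only on
a smaller set, where two coincidences occur at once. Put $Z=\G^5\Sigma$.

\begin{defi}\label{defi:E}
The \emph{exceptional set} $E\subset\Omega_T\times S^1$ consists of those
$(y,\theta)$ that satisfy at least one of the following conditions.
\begin{enumerate}
\item[(a)] The line $y+\RR\theta$ passes within $5w$ of $Z$, and $\theta$ is
within $\tau$ of $(z'-z)/|z'-z|$ for some distinct $z,z'\in Z$.
\item[(b)] The line $y+\RR\theta$ passes within $5w$ of $Z$, and $y$ or
$y+T\theta$ is within $\tau$ of $Z$.
\item[(c)] For some orientation-reversing $g\in\G^2$, the point $y$ is within $w$
of the axis of $g$, and $\theta$ is within $\tau$ of a unit vector along that
axis.
\end{enumerate}
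\end{defi}

We have $\#Z\leq Ch^{-5\delta}$. Integrating first in $y$, we find
\begin{equation}\label{measureE}
|E|\leq CTw\tau\,(\#Z)^3\leq Ch^{\frac12+\frac17-25\delta}.
\end{equation}

\begin{prop}\label{prop:vertex}
If $\eta\in\Ann$ and $(y,\theta)\in B\setminus E$, then
$|J_j(y,\eta)|\leq Ch^{\frac1{12}-10\delta}$ for $j=0,1$.
\end{prop}

\begin{proof}
Let $\gamma$ be the geodesic with initial data $(y,\theta)$. Let $t_1$ be the
first time at which $\dist(\gamma(t_1),\Sigma)=w$, and let $v$ be the nearby
vertex. Its developed position $z=g_{t_1}v\in\G\Sigma$ satisfies
$|y+t_1\theta-z|=w$. Since (b) fails,
$$
\tau/2\leq t_1\leq T-\tau/2.
$$
Proposition~\ref{prop:transport} gives $e^{-it_1P}\varphi=\psi+O(h^\infty)$ with
$\psi=U(t_1)$. In the developed picture $\psi$ is supported in
$D(y+t_1\theta,w_0/2)$, and $\|\psi\|_{L^\infty}\leq\|\hat\varphi\|_{L^1}\leq
Ch^{-1/2}$.

\smallskip\noindent\emph{Step 1: cutting the packet.}
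Let $S$ be the strip of points within $w_1$ of the line $z+\RR\theta$. Write
$\varphi'$ for the narrow packet with parameters $(y',\eta')$. By
\eqref{inversion},
\begin{equation}\label{cutting}
\psi=\psi_0+\frac1{(2\pi)^2}\int_{y'\notin S}\int\ang{\psi,\varphi'}\,\varphi'\,
d\eta'\,dy',\qquad
\psi_0=\psi\int_Sa_{h^{2/3}}(\cdot-y')^2\,dy'.
\end{equation}
Here $|\psi_0|\leq|\psi|$, and $\psi_0$ is supported within $2w_1$ of the line.
Hence
$$
\|\psi_0\|_{L^2}^2\leq Ch^{-1}w_0w_1=Ch^{\frac16-16\delta}.
$$
By unitarity and \eqref{fbounds}, $\psi_0$ contributes
$O(h^{\frac1{12}-10\delta})$ to $J_j$.

The coefficient $\ang{\psi,\varphi'}$ vanishes unless $|y'-y-t_1\theta|\leq w_0$.
By \eqref{frequency} it is $O(h^\infty\ang{\eta'}^{-\infty})$ unless
$|\eta'-\eta|\leq2h^{-\frac23-\delta}$. So it suffices to prove that
\begin{equation}\label{noreturn}
\ang{e^{-i(T-t_1)P}\varphi',\ \iota^jf(P)\varphi}=O(h^\infty)
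\end{equation}
uniformly for $y'\notin S$ and $\eta'$ subject to these two conditions. For such
parameters,
$$
|y'-z|\leq2w,\qquad|\theta'-\theta|\leq Ch^{\frac13-5\delta}.
$$
In particular $T|\theta'-\theta|\ll w_2$.

\smallskip\noindent\emph{Step 2: the narrow packets miss the vertices.}
Let $\gamma'$ be the geodesic with initial data $(y',\theta')$. We check
\eqref{clearance} for $0\leq t\leq T-t_1$, that is,
$$
\dist(\gamma'(t),\Sigma)\geq h^{-7\delta}(h^{2/3}+th^{1/3}).
$$
For $t\leq\tau/4$ the geodesic stays in a conic neighborhood of $v$, and its
distance to $\Sigma$ is $|y'+t\theta'-z|$. If $t\leq4w$, this distance is at
least $w_1-4w|\theta'-\theta|\geq w_1/2$, because $y'\notin S$. If
$4w\leq t\leq\tau/4$, it is at least $t/2$. In both cases the required
inequality holds.

For $\tau/4\leq t\leq T-t_1$ we claim that $\dist(\gamma'(t),\Sigma)>w_2$, which
is again sufficient. Otherwise, let $t$ be the first time in this range at which
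the claim fails. At $y'$ the developing map is $g\circ p$ with $g\in\G^2$, so at
$\gamma'(t)$ it has this form with $g\in\G^3$. Hence there is
$z'\in\G^3\Sigma$ with $|y'+t\theta'-z'|\leq w_2$. It follows that
$|z'-z-t\theta|\leq2w_2$. The direction of $z'-z$ then differs from $\theta$ by
$O(w_2/\tau)\ll\tau$, so (a) holds. This is a contradiction.

\smallskip\noindent\emph{Step 3: the narrow packets do not return.}
By Proposition~\ref{prop:transport} and Lemma~\ref{lemma:local}, the two
functions in \eqref{noreturn} are supported, modulo $O(h^\infty)$, in discs of
radius $o(w_2)$ about $\gamma'(T-t_1)$ and $\iota^jy$ respectively. If these
discs are disjoint, we are done. If they meet, both lie in the Euclidean disc
$D(\gamma'(T-t_1),c_0w_2)$. The developing map on this disc equals $g\circ p$
near $\iota^jy$, for some $g\in\G^4$, and
$$
|gy-y-T\theta|\leq w_2.
$$
Modulo $O(h^\infty)$, the left side of \eqref{noreturn} is now the inner product
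in $L^2(\RR^2)$ of $e^{-i(T-t_1)|D|}\varphi'$ with $(f(|D|)\varphi)\circ g^{-1}$.
By \eqref{frequency}, this is $O(h^\infty)$ unless
$|dg\,\theta-\theta|\leq Ch^{\frac13-5\delta}$. But in that case
$$
gz=gy+t_1\,dg\,\theta+O(w)=y+T\theta+t_1\theta+O(w_2)=z+T\theta+O(w_2).
$$
Both $z$ and $gz$ belong to $Z$, so (a) holds, which is again a contradiction.
This proves \eqref{noreturn}.
\end{proof}

\section{Geodesic loops}\label{section:loops}

By a \emph{loop} at $y\in\Omega_T$ we mean a geodesic segment of
$X\setminus\Sigma$ from $y$ to $y$. Its initial and final directions may differ.
Its unfolding isometry $g$ preserves orientation, and it develops onto the
segment $[y,gy]$. Let $\Loops(y)\subset\G$ be the set of unfolding isometries of
the loops at $y$ that have length within $w_0$ of $T$ and stay at distance
greater than $4w$ from $\Sigma$.

The kernel of $F(|D|)$ is $K_0(|x-x'|)$, where
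\begin{equation}\label{K0}
K_0(\ell)=\frac1{2\pi}\int_0^\infty f(\mu)e^{-iT\mu}\,\mathsf J_0(\ell\mu)\,
\mu\,d\mu
\end{equation}
and $\mathsf J_0$ is the Bessel function.

\begin{prop}\label{prop:trace}
With $\rho=h^{1/2}$,
$$
\Tr F=\int_{\Omega_T}\sum_{g\in\Loops(y)}\int_{\RR^2}K_0(|gx-x|)\,
a_\rho(x-y)^2\,dx\,dy+O(h^{-\frac32+\frac1{20}}).
$$
\end{prop}

\begin{proof}
We start from Lemma~\ref{lemma:reduction}. By \eqref{measureE}, the set $E$
contributes $O(h^{-\frac32+\frac17-27\delta})$. By \eqref{measureB} and
Proposition~\ref{prop:vertex}, the set $B\setminus E$ contributes
$O(h^{-\frac32+\frac1{12}-21\delta})$. Since $\delta\leq10^{-3}$, both are
$O(h^{-\frac32+\frac1{20}})$.

For an isometry $g$ of the plane and the wide packet $\varphi=\varphi_{y,\eta}$,
set
$$
I_g(y,\eta)=\ang{e^{-iT|D|}\varphi,\ (f(|D|)\varphi)\circ g^{-1}}
=\ang{F(|D|)\varphi,\ \varphi\circ g^{-1}}.
$$
Let $\eta\in\Ann$. By Lemmas~\ref{lemma:local} and \ref{lemma:free} and by
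\eqref{frequency}, we have $I_g=O(h^\infty)$ unless
\begin{equation}\label{closing}
|gy-y-T\theta|\leq w_0\quad\text{and}\quad|dg\,\theta-\theta|\leq w_0/T.
\end{equation}
If $(y,\theta)\notin B$, then Proposition~\ref{prop:transport} applies up to time
$T$. It gives $J_j=O(h^\infty)$ when $\dist(\gamma(T),\iota^jy)>w_0$. Otherwise it
gives
\begin{equation}\label{JI}
J_j=I_g+O(h^\infty),
\end{equation}
where $g\circ p$ is the developing map of $D(\gamma(T),c_0w)$ near $\iota^jy$.
Here $g\in\G^2$, and $g$ preserves orientation exactly when $j=0$.

Suppose that $g$ reverses orientation and satisfies \eqref{closing}. Then the
component of $\theta$ normal to the axis of $g$ is at most $w_0/2T$, and $y$ is
within $w_0$ of that axis. This is condition (c). Hence $J_1=O(h^\infty)$ outside
$B\cup E$.

We claim that for $(y,\theta)\notin E$,
\begin{equation}\label{loopsum}
\mathbf 1_{(y,\theta)\notin B}\,J_0=\sum_{g\in\Loops(y)}I_g+O(h^\infty).
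\end{equation}
Suppose first that some $g\in\Loops(y)$ satisfies \eqref{closing}. The segment
$[y,y+T\theta]$ is then within $w_0$ of $[y,gy]$, so $\gamma$ follows the loop.
Therefore $(y,\theta)\notin B$, and $g$ is the isometry in \eqref{JI}. In
particular there is only one such $g$, and \eqref{loopsum} holds.

Suppose next that no element of $\Loops(y)$ satisfies \eqref{closing}. Then
\eqref{loopsum} can fail only if $(y,\theta)\notin B$ and the isometry $g$ in
\eqref{JI} satisfies \eqref{closing}. In that case $[y,gy]$ is within $w_0$ of
$[y,y+T\theta]$, so it is the development of a loop with unfolding isometry $g$.
Since $g\notin\Loops(y)$, this loop comes within $4w$ of $\Sigma$. Thus
$|y+t\theta-z|\leq5w$ for some $z\in\G\Sigma$ and some $t\in[0,T]$. Now
\eqref{closing} gives $gz=z+T\theta+O(w)$, so (a) holds, contrary to assumption.
This proves \eqref{loopsum}.

The integral of $\sum_{g\in\Loops(y)}|I_g|$ over $\eta\in\Ann$, $(y,\theta)\in E$
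is $O(h^{-\frac32+\frac17-28\delta})$. For $\eta\notin\Ann$ we have
$I_g=O(h^\infty\ang{\eta}^{-\infty})$. We may therefore integrate the right side
of \eqref{loopsum} over all of $\Omega_T\times\RR^2$. The proposition follows
from \eqref{inversion}.
\end{proof}

The test function \eqref{testfunction} was chosen so that different loops cannot
cancel.

\begin{prop}\label{prop:lower}
Let $L$ be as in Theorem~\ref{theorem:main}. There is $c>0$ such that, for small
$h$ and every integer multiple $T$ of $L$ satisfying \eqref{standing},
$$
\Re\big(e^{i\pi/4}\Tr F\big)\geq c\,T^{-1/2}h^{-3/2}.
$$
\end{prop}

\begin{proof}
Let $|\ell-T|\leq1$, and insert in \eqref{K0} the expansion
$$
\mathsf J_0(s)=(2\pi s)^{-1/2}\big(e^{i(s-\pi/4)}+e^{-i(s-\pi/4)}\big)+O(s^{-3/2}).
$$
The second exponential contributes $O(h^\infty)$, and the remainder contributes
$O(h^{-1/2}\ell^{-3/2}\log(1/h))$. In the first term, removing the factor
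$1-\chi(h^{1-4\delta}\mu)$ changes the integral by $O(h^{-1+4\delta})$. So
$$
e^{i\pi/4}K_0(\ell)=(2\pi)^{-3/2}(h\ell)^{-1/2}
\Big(\int_0^\infty\beta(h\mu)e^{i(\ell-T)\mu}\,d\mu+O(h^{-1+4\delta})\Big).
$$
The real part of the last integral is $(2h)^{-1}\hat\beta((\ell-T)/h)\geq0$.
Consequently
\begin{equation}\label{positivity}
\Re\big(e^{i\pi/4}K_0(\ell)\big)\geq-CT^{-1/2}h^{-\frac32+4\delta},\qquad
\Re\big(e^{i\pi/4}K_0(T)\big)\geq c\,T^{-1/2}h^{-\frac32}.
\end{equation}

The periodic ray lifts to a closed geodesic of length $L$. Its unfolding isometry
preserves orientation and fixes the direction of the geodesic, so it is a
translation. Nearby parallel geodesics are therefore closed as well, have length
$L$, and stay at a fixed distance from $\Sigma$. Hence there is a disc in
$\Omega$, independent of $h$ and $T$, at each point $y$ of which $\Loops(y)$
contains a translation of length $T$.

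Multiply the formula of Proposition~\ref{prop:trace} by $e^{i\pi/4}$ and take
real parts. By \eqref{positivity}, these translations contribute at least
$cT^{-1/2}h^{-3/2}$. Since $|\Omega_T|\,\#\G\leq Ch^{-3\delta}$, all the other
terms together contribute at least $-CT^{-1/2}h^{-\frac32+\delta}$. Finally
$h^{1/20}\ll T^{-1/2}$, so the remainder is negligible.
\end{proof}

\section{Proof of Theorems~\ref{theorem:main} and \ref{theorem:rational}}
\label{section:proof}

Write $d(\mu)=\dist(\mu,\frac{2\pi}L\ZZ)$. For a large integer $M$ consider
$$
G(\mu)=\Big(e^{-iL\mu}\,\frac{1+e^{-iL\mu}}2\Big)^M .
$$
This is a convex combination of the exponentials $e^{-imL\mu}$ with
$M\leq m\leq2M$. Assume that
\begin{equation}\label{Mcondition}
2ML\leq h^{-\delta},\qquad N(2ML+1)\leq h^{-\delta}.
\end{equation}
Then Proposition~\ref{prop:lower} applies to each $T=mL$, and so
\begin{equation}\label{lowerG}
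|\Tr(fG)|\geq c\,h^{-\frac32+\delta}.
\end{equation}
For $\mu=x-iy$ with $y\geq0$ we have $|e^{-iL\mu}|=e^{-Ly}$ and
$\frac14|1+e^{-iL\mu}|^2\leq1-e^{-Ly}\sin^2(Lx/2)$. Therefore
\begin{equation}\label{Gbound}
|G(\mu)|\leq\exp\big(-cM\min\{1,d(\mu)\}^2\big),\qquad\Im\mu\leq0.
\end{equation}

For $0<\alpha\leq1$ let
$$
n(h,\alpha)=\#\{\lambda\in\Res:\ \tfrac18h^{-1+4\delta}\leq|\lambda|\leq8h^{-1},\
d(\lambda)<\alpha\}.
$$

\begin{lemma}\label{lemma:upper}
Uniformly in $M$ and $\alpha$,
$$
|\Tr(fG)|\leq Ch^{-2\delta}n(h,\alpha)+Ch^{-4}e^{-cM\alpha^2}+C.
$$
\end{lemma}

\begin{proof}
Use a dyadic partition of unity to write $f=\sum f_R$, where $f_R$ is supported
in $(R/2,2R)$ and $\frac12h^{-1+4\delta}\leq R\leq2h^{-1}$. Apply
Proposition~\ref{prop:BP} to each $f_RG$. A given resonance lies in a bounded
number of the sets $\Lambda_R$, and these sets have $O(h^{-2})$ elements in all.
Each Lorentzian has integral one. So the resonances with $d(\lambda)<\alpha$
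contribute at most $Ch^{-2\delta}n(h,\alpha)$.

For the other terms we use the almost analytic extension
$$
\tilde f_R(x+iy)=\sum_{k\leq10}f_R^{(k)}(x)\frac{(iy)^k}{k!},\qquad|y|\leq1.
$$
By \eqref{fbounds} it satisfies $\tilde f_R=O(h^{-2\delta})$ and
$\bar\partial\tilde f_R=O(h^{10})$. Suppose that $d(\lambda)\geq\alpha$. For real
$\mu$,
$$
\frac1\pi\frac{|\Im\lambda|}{|\mu-\lambda|^2}
=\frac1{2\pi i}\Big(\frac1{\mu-\bar\lambda}-\frac1{\mu-\lambda}\Big).
$$
Choose $s\in\{\frac12,1\}$ with $|\Im\lambda+s|\geq\frac14$, and move the contour
to $\Im\mu=-s$ by Stokes' theorem. By \eqref{Gbound}, the integral over the new
contour is $O(h^{-2}e^{-cM})$. The residue $\tilde f_R(\lambda)G(\lambda)$, if it
occurs, is $O(h^{-2\delta}e^{-cM\alpha^2})$. The area integral is $O(h^9)$, since
$|G|\leq1$ and $|\mu-\lambda|^{-1}$ is locally integrable. We sum these bounds
over the $O(h^{-2})$ resonances. The terms containing $q_R$ are treated by the
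same shift of contour, and have no residues.
\end{proof}

Now take $M=\lceil C_1\alpha^{-2}\log(1/h)\rceil$, with $C_1$ so large that
$h^{-4}e^{-cM\alpha^2}\leq1$. Comparing Lemma~\ref{lemma:upper} with
\eqref{lowerG}, we conclude that for small $h$,
\begin{equation}\label{count}
n(h,\alpha)\geq c\,h^{-\frac32+3\delta}\qquad
\text{provided that \eqref{Mcondition} holds.}
\end{equation}

We may assume that $\eps\leq1$. Fix $\delta=\min\{\eps/5,10^{-3}\}$ and put
$h=8/r$. For large $r$, the resonances counted by $n(h,\alpha)$ satisfy
$r^{1-\eps}\leq|\lambda|\leq r$, and the lower bound in \eqref{count} exceeds
$r^{3/2-\eps}$. It remains only to verify \eqref{Mcondition}.

For Theorem~\ref{theorem:main} take $\alpha=\eps$. Then $M=O(\log(1/h))$, so
$N(2ML+1)=h^{-o(1)}$ by Proposition~\ref{prop:complexity}. Thus
\eqref{Mcondition} holds for small $h$. The sequence $\lambda_j$ is obtained by
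letting $\eps\to0$.

For Theorem~\ref{theorem:rational}, a periodic ray exists by
Proposition~\ref{prop:periodic}, and $N(T)=O(T^D)$ by
Proposition~\ref{prop:complexity}. Take $\alpha=r^{-\kappa}$ with
$\kappa=\delta/3D$. Then $M^D=O(h^{-2\delta/3}\log^D(1/h))$, so
\eqref{Mcondition} again holds for small $h$. \qed

\appendix

\section{Complexity of the billiard}\label{appendix:complexity}

Here we prove Proposition~\ref{prop:complexity}. Subexponential growth for
polygonal billiards is due to Katok \cite{Ka}; see also \cite{GKT,GH}. Since our
domain is unbounded and multiply connected, we include a proof. It uses the local
multiplicity argument familiar from piecewise isometries \cite{Bu}.

Let $Q$ be a rectangle containing $\Ob$ in its interior. Triangulate
$Q\cap\overline\Omega$, and lift the triangulation to both sheets of $X$. A
geodesic lying over $Q$ that misses the vertices of the triangulation crosses a
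sequence of edges and triangles $e_0,\Delta_1,e_1,\dots,\Delta_n,e_n$. We call
this sequence a \emph{code} of length $n$, and let $\nu(n)$ be the number of such
codes.

While it is near a vertex, a geodesic sweeps out an angle less than $\pi$. So it
crosses a bounded number of edges in unit time. A ray stays in $Q$ between its
first and last reflections. After a small perturbation, which does not change its
unfolding isometry, it misses the vertices of the triangulation. Hence
$$
N(T)\leq1+\sum_{n\leq C(T+1)}\nu(n),
$$
and it is enough to estimate $\nu$.

Fix $e_0$ and $\Delta_1$, and develop the triangles into the plane, so that the
geodesic becomes an oriented line $l$ crossing $e_0$. Let $z_j$ be the vertex of
$\Delta_j$ opposite to $e_{j-1}$. Given the code up to $\Delta_j$, the next edge
and triangle are determined by the side of $l$ on which $z_j$ lies.

Suppose that $\Ob$ is rational. The linear parts of the unfolding isometries then
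lie in a finite group, so the developed edge vectors lie in a finite set. All
possible $z_j$ with $j\leq n$ therefore lie in a set of $O(n^d)$ points, for some
$d$. Oriented lines can divide these points in only $O(n^{2d})$ ways, so
$\nu(n)=O(n^{2d})$.

In the general case, fix $k\geq1$ and an oriented line $l_0$ that meets the
closed edge $e_0$. We claim that the lines sufficiently close to $l_0$ produce at
most $Ck$ codes of length $k$, with $C$ independent of $k$ and $l_0$. Only
finitely many points can occur as $z_j$ with $j\leq k$. Each of those that is not
on $l_0$ lies on a fixed side of every line $l$ close to $l_0$. The others lie in
a segment of $l_0$ of length $O(k)$, on which the signed distance to $l$ is an
affine function. Cut this segment into unit pieces. Sort the lines into $O(k)$
groups, according to the sign of the affine function at the start of the segment
and the piece, if any, in which it vanishes. Within one group, the side of $z_j$
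can depend on $l$ only when $z_j$ lies in that piece. The triangles of a code
that have a vertex in the piece are crossed during a bounded time interval, so
this happens for a bounded number of $j$ in any one code. Each group therefore
produces a bounded number of codes, and the claim follows.

By compactness there is $\eps_k>0$ such that any set of lines crossing an edge,
of diameter at most $\eps_k$ in direction and in position at that edge, produces
at most $Ck$ codes of length $k$. Divide the lines crossing $e_0$ into
$O((n/\eps_k)^2)$ classes of diameter at most $c\,\eps_k/n$. Lines in one class
that share their code up to $e_j$, with $j\leq n$, are still $\eps_k$-close at
$e_j$. Proceeding in blocks of length $k$, we obtain
$$
\nu(n)\leq C(n/\eps_k)^2(Ck)^{1+n/k}.
$$
Thus $\limsup n^{-1}\log\nu(n)\leq k^{-1}\log(Ck)$ for every $k$. \qed

\section{Periodic rays for rational obstacles}\label{appendix:periodic}

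Here we prove Proposition~\ref{prop:periodic}. We use two known facts about a
closed connected translation surface with a nonempty finite set of singular
points, some of which may be only marked points.
\begin{enumerate}
\item[(i)] A forward-infinite trajectory in a direction $\theta$ is either
closed, or dense in the surface, or dense in a domain bounded by finitely many
saddle connections parallel to $\theta$ \cite[\S11]{Str}.
\item[(ii)] If the surface has area $A$ and the cone angles at the singular
points add up to $2\pi m$, then it contains a cylinder of closed geodesics with
circumference at most $2^{2^{4m}}\sqrt A$ and area at least $A/m$. This is
Vorobets' quantitative form \cite[Theorem 1.3]{Vo} of a theorem of Masur
\cite{Ma}.
\end{enumerate}

Choose the rectangle $Q$ with one side parallel to a side of $\Ob$. Then
$Q\cap\overline\Omega$ is a rational billiard table. It unfolds to a closed
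translation surface $Y$ \cite{ZK}, on which we mark all preimages of vertices.
Let $W\subset Y$ be the compact set lying over the convex hull of $\Ob$. It is
disjoint from the preimage of $\partial Q$. So it suffices to find a closed
geodesic in a small neighborhood of $W$.

A ray that leaves the convex hull of $\Ob$ never returns. Since $\Ob$ is
trapping, $W$ therefore contains geodesic segments $\gamma_j$ whose lengths tend
to infinity. After passing to a subsequence, their directions converge to some
$\theta$, and they converge locally uniformly to a path $\gamma:[0,\infty)\to W$
made of segments in the direction $\theta$.

Suppose first that $\gamma$ meets singular points infinitely often. By a diagonal
argument we may assume that, at each such passage, all $\gamma_j$ with $j$ large
go by on the same side of $\gamma$. On that side $\gamma$ makes the angle $\pi$.
In the developed picture $\gamma_j$ and $\gamma$ are straight lines, so the side
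changes at most once along $\gamma$. From some time on, each saddle connection of
$\gamma$ thus determines the next. There are finitely many saddle connections in
the direction $\theta$, so $\gamma$ is eventually periodic. A closed chain of
saddle connections with all angles equal to $\pi$ on one side bounds a cylinder
on that side. This cylinder contains closed geodesics arbitrarily close to $W$.

Otherwise a tail of $\gamma$ is a forward-infinite trajectory in $W$. If it is
closed, we are done. If not, then since $W\neq Y$, fact (i) shows that $W$
contains a domain $Y_0$ bounded by saddle connections parallel to $\theta$. Glue
the metric completion of $Y_0$ along its boundary to its mirror image in a line
parallel to $\theta$. The result is a closed translation surface, whose seam is
parallel to $\theta$ and has some finite length $\ell$.

Apply to this surface the linear map that multiplies $\theta$ by $e^{-t}$ and
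$\theta^\perp$ by $e^t$. The area and the cone angles do not change. By (ii), the
new surface contains a cylinder whose height is bounded below independently of
$t$. The seam now has length $\ell e^{-t}$, so the heights of the closed
geodesics of this cylinder that meet it form a set of measure at most
$\ell e^{-t}$. For large $t$, some closed geodesic therefore misses the seam.
Undoing the linear map, and reflecting if necessary, we obtain a closed geodesic
in $Y_0\subset W$. \qed

\end{document}
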